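# Kolmogorov's Uniform Limit Theorem over Convex Sets via Conjugate Smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolmogorov showed that a sum of $n$ independent, identically distributed real variables is close to an infinitely divisible law, at a rate that does not depend on their distribution. In $\mathbb R^d$, this uniformity has been available for orthants and for polyhedra with a bounded number of faces. We establish it for all convex sets. For every law on $\mathbb R^d$, with no moment conditions, the sum is within $Cd\,n^{-1/3}$ of a shifted accompanying compound Poisson law, where $C$ is absolute. For symmetric laws the bound becomes $Cd^{3/2}n^{-1/2}$, and consecutive sums are within $Cd\,n^{-1/2}$ of each other. All three exponents of $n$ are optimal for these approximations. The proof smooths the distance to a convex set by perturbing its conjugate. The resulting gradient is bounded and monotone, which yields a Kolmogorov–Rogozin inequality for convex shells.

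## I. Introduction

Error bounds in limit theorems usually depend on the law of the data through its moments or tails. Kolmogorov [1] found that this dependence disappears when the approximating law may be any infinitely divisible law. In several dimensions, the strength of such a statement depends on the sets being tested. Convex sets are the customary choice, since they form an affine-invariant class that contains all balls, ellipsoids and polyhedra. This article proves the uniform theorem for that class.

*Notation:* Boldface letters are random, and a prime on a summand indicates an independent copy. The standard Euclidean norm is $\|\cdot\|$, the order $\preceq$ is the positive semidefinite order, and $s_+=\max\{s,0\}$. The derivative along $v$ is $\partial_v$, and $W_1$ is the Wasserstein distance of order one. The letter $C$ stands for absolute constants that may change between lines.

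### A. Problem Formulation

Let $\mathbf x,\mathbf x_1,\mathbf x_2,\dots$ be independent with an arbitrary law $F$ on $\mathbb R^d$. Let $\boldsymbol\nu_m$ be an independent Poisson variable with mean $m$. For $a\in\mathbb R^d$, define

$$
\mathbf s_m=\sum_{i=1}^m\mathbf x_i,\qquad 
\mathbf w_m(a)=ma+\sum_{i=1}^{\boldsymbol\nu_m}(\mathbf x_i-a).\tag{1}
$$

The law of $\mathbf w_m(a)$ is infinitely divisible. It is called the *accompanying law* with center $a$. We measure errors in the convex distance

$$
\rho(\mathbf u,\mathbf v)=\sup_{A}\,\big|\mathbb P(\mathbf u\in A)-\mathbb P(\mathbf v\in A)\big|,\tag{2}
$$

where $A$ ranges over the convex Borel sets. Compact convex sets give the same supremum, by inner regularity and because the convex hull of a compact set is compact. The distance is unchanged when the same invertible affine map is applied to both vectors.

The question is whether, and how fast,

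$$
\sup_F\,\inf_a\ \rho\big(\mathbf s_n,\mathbf w_n(a)\big)\longrightarrow0 .\tag{3}
$$

There are two difficulties. First, $F$ supplies no natural scale, and its tails may differ arbitrarily between directions. Second, a convex set is not described by boundedly many linear functionals, so one-dimensional concentration inequalities do not control the mass near its boundary.

### B. Related Works in the Literature

On the line, Kolmogorov's original rate was $n^{-1/5}$. Le Cam [2] obtained $n^{-1/3}$ with accompanying laws, and Ibragimov and Presman [3] showed that this order is optimal for them. Arak proved that the optimal order over all infinitely divisible laws is $n^{-2/3}$; see the monograph [4]. In total variation the uniform theorem is false [5].

In $\mathbb R^d$, Presman [6] proved the bound $c(d)n^{-1/3}$ for distribution functions, that is, for orthants. For symmetric laws, Zaitsev [7] obtained $c(d)n^{-1/2}$ in the same metric, both for accompanying laws and for consecutive sums. Götze and Zaitsev [8] treated polyhedra, with constants that depend on the number of faces. Over all convex sets, Zaitsev [9] bounded $\rho(\mathbf s_n,\mathbf s_{n+1})$ by $c(F)n^{-1/2}$ for nondegenerate $F$, with a constant that depends on the law. We know of no earlier proof of (3) in any dimension $d\ge2$.

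Gaussian approximation over convex sets is much better understood. Following Bentkus [10], Ling [11] obtained a third-moment bound with an absolute constant, and Zhilova [12] obtained sharp bounds under higher moments. These results do not give (3), since $\mathbf s_n$ need not be close to any Gaussian vector.

Our main tool comes from optimization. Vlaski, Vandenberghe and Sayed [13], building on Nesterov [14], handle non-smooth regularizers by adding a strongly convex term to the conjugate and then working with the monotone gradient of the result. We apply this construction to the distance from a convex set.

Several other ideas are borrowed. Chen and Fang [15] used a truncated projection field in Stein's identity to bound convex shells under third moments, and theirs is the closest precursor of Theorem 1. The separation of a centered core from rare large summands goes back to [1], [2]. Lemma 2 is due to Lasry and Lions [16]. The use of exchangeability to cancel third-order terms appears in [17], [18]. The normalization in Lemma 4 is a scatter estimate of Maronna's type [19].

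### C. Contributions

We prove that for every $d$, $n$ and $F$,

$$
\rho\big(\mathbf s_n,\mathbf w_n(a)\big)\le Cd\,n^{-1/3}\quad\text{for some }a\in\mathbb R^d,\tag{4}
$$

and that for symmetric $F$,

$$
\rho\big(\mathbf s_n,\mathbf w_n(0)\big)\le Cd^{3/2}n^{-1/2},\qquad 
\rho(\mathbf s_n,\mathbf s_{n+1})\le Cd\,n^{-1/2}.\tag{5}
$$

Thus the rates known for orthants hold for all convex sets at once, with constants polynomial in the dimension. We do not determine the best powers of $d$, or whether other infinitely divisible laws attain Arak's rate over convex sets.

The analysis has two main steps. The first shows that any sum of independent vectors puts little mass on a thin shell around a convex set. The second uses this fact, applied to one half of the sum, to replace the other half by its accompanying law. Some intermediate statements use the following condition, which is removed in the final theorems.

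**Assumption 1 (Regular law).** The law $F$ has a density and bounded support.

## II. Smoothing Formulation

### A. Construction of the Smooth Distance

Let $A$ be nonempty, compact and convex, with support function $h_A$. Write $R_A(x)=\operatorname{dist}(x,A)$. The conjugate of $R_A$ equals $h_A$ on the unit ball and $+\infty$ outside it.

**Definition 1 (Smooth distance).** For $\delta>0$, let

$$
R_A^\delta(x)=\max_{\|w\|\le1}\Big\{w^{\mathsf T}x-h_A(w)-\frac\delta2\|w\|^2\Big\}.\tag{6}
$$

This function is convex and differentiable, and its gradient is the maximizer in (6); see [14] or [13, Theorem 1]. Hence $g=\nabla R_A^\delta$ is monotone and satisfies $\|g\|\le1$. Near $A$, the gradient also grows at a definite rate in the outward direction.

**Lemma 1 (Outward growth).** Let $\delta=t+r$ with $t,r>0$, and suppose $0<R_A(x)\le t$. Let $u$ be the unit vector pointing to $x$ from its projection on $A$. Then, for $\|\xi\|\le r$,

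$$
\xi^{\mathsf T}\big(g(x+\xi)-g(x)\big)\ge\frac{(u^{\mathsf T}\xi)_+^2}{2\delta}.\tag{7}
$$

*Proof:* Appendix A. ∎

### B. Concentration on Convex Shells

By monotonicity, a long increment changes $g$ along its own direction at least as much as a shortened one does. We may therefore clip the increments, and no moments are needed. Define

$$
[y]_r=y\,\min\{1,r/\|y\|\},\qquad [0]_r=0 .
$$

**Theorem 1 (Shell inequality).** Let $\mathbf x_1,\dots,\mathbf x_m$ be independent random vectors, not necessarily identically distributed, with sum $\mathbf s$. Put $\boldsymbol\xi_i=[\mathbf x_i'-\mathbf x_i]_r$, and suppose that for some $\sigma,\tau>0$,

$$
\sum_i\mathbb E\,\boldsymbol\xi_i\boldsymbol\xi_i^{\mathsf T}\succeq\sigma^2I,\qquad 
\sum_i\mathbb E\|\boldsymbol\xi_i\|^2\le\tau^2 .
$$

Then, for every nonempty compact convex $A$ and every $t>0$,

$$
\mathbb P\big(0<R_A(\mathbf s)\le t\big)\le\frac{8\,(t+2r)\,\tau}{\sigma^2}.\tag{8}
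$$

*Proof:* Appendix B. ∎

For $d=1$, this is the Kolmogorov–Rogozin inequality in Esseen's truncated-variance form.

### C. Smoothing of Lipschitz Test Functions

We also need to smooth functions that are not convex. Two successive quadratic convolutions do this at a cost independent of $d$.

**Lemma 2 (Double envelope [16]).** For every 1-Lipschitz $f$ and every $\epsilon>0$, there is a 1-Lipschitz $f^\epsilon$ with $|f-f^\epsilon|\le\epsilon$ whose gradient is $1/\epsilon$-Lipschitz.

*Proof:* The short argument is recalled in Appendix C. ∎

## III. Convergence Analysis

### A. Gaussian Reference for Bounded Summands

The Gaussian law serves as an intermediate reference for the bounded parts of $F$. Their covariance may be arbitrarily ill-conditioned. The bounds of [20], [21] allow this but lose a logarithmic factor in the number of summands, which would spoil the rates in (4)–(5). Lemma 2 lets us avoid that loss in $W_1$.

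**Lemma 3 (Wasserstein bound).** Let $\boldsymbol\zeta_i$ be independent and centered, with $\|\boldsymbol\zeta_i\|\le b$. Let $\Gamma$ be the covariance of their sum. Then

$$
W_1\Big(\sum_i\boldsymbol\zeta_i,\ \mathcal N(0,\Gamma)\Big)\le7b\sqrt d .\tag{9}
$$

*Proof:* Appendix D. ∎

Suppose the $\boldsymbol\zeta_i$ are also identically distributed. Their common covariance has trace at most $b^2$, so the Gaussian references for $j$ and $k$ summands can be coupled by scaling. This gives

$$
W_1\Big(\sum_{i\le j}\boldsymbol\zeta_i,\ \sum_{i\le k}\boldsymbol\zeta_i\Big)\le14b\sqrt d+b\,\big|\sqrt j-\sqrt k\big| .\tag{10}
$$

### B. Basis Transformation

We next choose coordinates in which clipping is rare and the clipped increments are nearly isotropic.

**Lemma 4 (Clipped whitening).** Let Assumption 1 hold and let $\kappa>d$. There is an invertible matrix $M_\kappa$ such that $\boldsymbol\xi=[M_\kappa(\mathbf x'-\mathbf x)]_{\sqrt\kappa}$ satisfies

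$$
\tfrac12I\preceq\mathbb E\,\boldsymbol\xi\boldsymbol\xi^{\mathsf T}\preceq I .
$$

With $\|x\|_\kappa=\|M_\kappa x\|$, it holds that

$$
\mathbb P\big(\|\mathbf x'-\mathbf x\|_\kappa>\sqrt\kappa\big)\le d/\kappa .\tag{11}
$$

*Proof:* Appendix E. ∎

The norm $\|\cdot\|_\kappa$ depends only on the law of $\mathbf x'-\mathbf x$, so translating $F$ does not affect it. In this norm, Theorem 1 shows that sums are insensitive to small shifts.

**Lemma 5 (Response to shifts).** Let Assumption 1 hold and let $\kappa>d$. Let $\mathbf h$ be either $\mathbf s_m$ or $\mathbf w_m(0)$, with $m\ge1$. For all $x,y\in\mathbb R^d$,

$$
\rho(\mathbf h+x,\mathbf h+y)\le23\sqrt{d/m}\,\big(\|x-y\|_\kappa+2\sqrt\kappa\big).\tag{12}
$$

*Proof:* Appendix F. ∎

### C. Convex-Distance Bounds

We now divide $F$ into layers, each measured in its own norm. Outer layers have larger jumps, but their counts are closer to Poisson. The next lemma balances these two effects.

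**Lemma 6 (Layered Poissonization).** Let Assumption 1 hold and let $n\ge2$. Let $B_1,\dots,B_{J+1}$ be a Borel partition of $\mathbb R^d$, and put $P_l=F(B_l\cup\dots\cup B_{J+1})$. Suppose that for each $l\le J$ there is $\kappa_l>d$ with

$$
\mathbb E\big[\mathbf x\,1\{\mathbf x\in B_l\}\big]=0,\qquad 
B_l\subseteq\big\{x:\|x\|_{\kappa_l}\le2\sqrt{\kappa_l}\big\}.
$$

Then

$$
\rho\big(\mathbf s_n,\mathbf w_n(0)\big)\le2P_{J+1}+\frac{Cd}{\sqrt n}\sum_{l=1}^J\sqrt{\kappa_l}\,P_l^{3/4}.\tag{13}
$$

*Proof:* Appendix G. ∎

To remove Assumption 1, we use the laws $F_k$ of $\mathbf x\,1\{\|\mathbf x\|\le k\}+\mathbf e/k$, where $\mathbf e$ is independent and uniform on the unit ball. They satisfy Assumption 1, converge weakly to $F$, and are symmetric when $F$ is.

**Lemma 7 (Weak limits).** If $\mathbf u_k\to\mathbf u$ and $\mathbf v_k\to\mathbf v$ in law, then $\rho(\mathbf u,\mathbf v)\le\liminf_k\rho(\mathbf u_k,\mathbf v_k)$.

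*Proof:* Appendix H. ∎

**Theorem 2 (Uniform limit theorem over convex sets).** There is an absolute constant $C$ such that, for all $d,n\ge1$ and every law $F$ on $\mathbb R^d$, some $a\in\mathbb R^d$ satisfies

$$
\rho\big(\mathbf s_n,\mathbf w_n(a)\big)\le Cd\,n^{-1/3}.
$$

*Proof:* Put $\kappa=n^{1/3}$. We may assume $\kappa>d$, since the bound is otherwise trivial.

Suppose first that Assumption 1 holds. By (11) and Fubini's theorem, some $\|\cdot\|_\kappa$-ball $B_1$ of radius $\sqrt\kappa$ has $F(B_1)\ge1-d/\kappa$. Let $a=\mathbb E[\mathbf x\mid\mathbf x\in B_1]$, which lies in $B_1$. Translate $F$ by $-a$. This moves both $\mathbf s_n$ and $\mathbf w_n(a)$ by $-na$, and Lemma 6 then applies with $J=1$. Hence

$$
\rho\big(\mathbf s_n,\mathbf w_n(a)\big)\le\frac{2d}{\kappa}+Cd\sqrt{\frac\kappa n}\le C_0\,d\,n^{-1/3}
$$

for an absolute constant $C_0\ge1$.

For general $F$, we prove the theorem with $C=4C_0$, so we may assume $C_0dn^{-1/3}<1/4$. Apply the preceding bound to $F_k$, with centers $a_k$. By tightness, a fixed ball contains $\mathbf s_n^{(k)}$ with probability at least $3/4$ for all $k$. With probability at least $1/2$, the same ball therefore contains

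$$
\mathbf w_n^{(k)}(a_k)=\sum_{i\le\boldsymbol\nu_n}\mathbf x_i^{(k)}+(n-\boldsymbol\nu_n)a_k .
$$

The random sum on the right is tight in $k$. If $\|a_k\|\to\infty$ along a subsequence, the probability of the ball would have upper limit at most $\mathbb P(\boldsymbol\nu_n=n)\le1/e$, a contradiction. So a subsequence of $a_k$ converges to some $a$, and Lemma 7 completes the proof. ∎

## IV. Application: Symmetric Summands

### A. Faster Rates

When $F$ is symmetric, every symmetric layer is centered. Lemma 6 can then be used with arbitrarily many layers.

**Theorem 3 (Symmetric laws).** If $\mathbf x$ and $-\mathbf x$ have the same law, both bounds in (5) hold for all $d,n\ge1$.

*Proof:* By Lemma 7, we may impose Assumption 1. The case $n=1$ is trivial. Put $\kappa_l=2^ld$ for $l\ge1$, and define

$$
B_l=\{x:\|x\|_{\kappa_l}\le\sqrt{\kappa_l}\}\setminus(B_1\cup\dots\cup B_{l-1}).
$$

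These sets are symmetric. We have $2\mathbf x=(\mathbf x-\mathbf x')+(\mathbf x+\mathbf x')$, and the two terms have the same law. So (11) gives $\mathbb P(\|\mathbf x\|_{\kappa_l}>\sqrt{\kappa_l})\le2^{1-l}$. Consequently,

$$
P_l=1-F(B_1\cup\dots\cup B_{l-1})\le2^{2-l}.
$$

Apply Lemma 6 to $B_1,\dots,B_J$ and the complement of their union, and let $J\to\infty$:

$$
\rho\big(\mathbf s_n,\mathbf w_n(0)\big)\le\frac{Cd^{3/2}}{\sqrt n}\sum_{l\ge1}2^{l/2}\,2^{-3l/4}\le\frac{Cd^{3/2}}{\sqrt n}.
$$

For the second bound, condition on $\mathbf x_{n+1}$. When it lies in $B_l$, use Lemma 5 with $\kappa=\kappa_l$. This gives

$$
\rho(\mathbf s_n,\mathbf s_{n+1})\le\sum_{l\ge1}P_l\cdot69\sqrt{d\kappa_l/n}\le\frac{Cd}{\sqrt n}.\qquad\blacksquare
$$

### B. Sharpness

The exponent $1/3$ in Theorem 2 cannot be improved for accompanying laws, even when $d=1$ [3]. The following examples address the other exponents and the role of the dimension.

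**Example 1 (Parity).** Let $\mathbf x=\pm1$ with equal probabilities, and let $n$ be even. The convex set $\{1\}$ has probability zero for $\mathbf s_n$. By the local limit theorem, it has probability of order $n^{-1/2}$ for both $\mathbf s_{n+1}$ and $\mathbf w_n(0)$. Both exponents in (5) are therefore optimal.

**Example 2 (Dimension).** Let $F=\mathcal N(0,I_d)$. Given $a$, let $\Pi$ be the orthogonal projection onto a hyperplane orthogonal to $a$. Consider the cylinder

$$
\big\{x:\|\Pi x\|^2\le(n+\tfrac12)(d-1)\big\}.
$$

For fixed $n$ and $d\to\infty$, its probability tends to $1$ for $\mathbf s_n$ and to $\mathbb P(\boldsymbol\nu_n\le n)$ for $\mathbf w_n(a)$. The latter is close to $1/2$ for large $n$. Thus (3) cannot hold uniformly in $d$.

## Appendix A: Proof of Lemma 1

Let $\varrho=R_A(x)$. The projection property gives $u^{\mathsf T}x-h_A(u)=\varrho$, while $w^{\mathsf T}x-h_A(w)\le\varrho\|w\|$ for every $w$. Since $\varrho\le\delta$, the maximum in (6) is attained at $(\varrho/\delta)u$. Hence

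$$
R_A^\delta(x)=\frac{\varrho^2}{2\delta},\qquad g(x)=\frac\varrho\delta\,u .
$$

Let $s=u^{\mathsf T}\xi$. If $s\le0$, then (7) is the monotonicity of $g$. If $s>0$, the vector $w=(\varrho+s)u/\delta$ is feasible in (6), so $R_A^\delta(x+\xi)\ge(\varrho+s)^2/(2\delta)$. By convexity,

$$
\xi^{\mathsf T}g(x+\xi)\ge R_A^\delta(x+\xi)-R_A^\delta(x)\ge\frac{2\varrho s+s^2}{2\delta}.
$$

Subtracting $\xi^{\mathsf T}g(x)=\varrho s/\delta$ gives (7).

## Appendix B: Proof of Theorem 1

Take $\delta=t+r$. Let $\mathbf s^i=\mathbf s+\mathbf x_i'-\mathbf x_i$, and define

$$
\mathbf Q=\sum_i\boldsymbol\xi_i^{\mathsf T}\big(g(\mathbf s^i)-g(\mathbf s)\big).
$$

*Upper bound.* Exchanging $\mathbf x_i$ and $\mathbf x_i'$ preserves the joint law, swaps $\mathbf s$ with $\mathbf s^i$, and negates $\boldsymbol\xi_i$. The $\boldsymbol\xi_i$ are independent and symmetric, and $\|g\|\le1$. Therefore

$$
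\mathbb E\,\mathbf Q=-2\,\mathbb E\Big[\Big(\sum_i\boldsymbol\xi_i\Big)^{\mathsf T}g(\mathbf s)\Big]\le2\,\mathbb E\Big\|\sum_i\boldsymbol\xi_i\Big\|\le2\tau .\tag{14}
$$

*Lower bound.* We have $\mathbf s^i=\mathbf s+\lambda\boldsymbol\xi_i$ for some $\lambda\ge1$. Monotonicity along this ray gives

$$
\boldsymbol\xi_i^{\mathsf T}\big(g(\mathbf s^i)-g(\mathbf s)\big)\ge\boldsymbol\xi_i^{\mathsf T}\big(g(\mathbf s+\boldsymbol\xi_i)-g(\mathbf s)\big)\ge0 .
$$

The normal direction in Lemma 1 depends on $\mathbf s$, so we control all directions at once through

$$
\boldsymbol\Omega=\sup_{\|u\|\le1}\sum_i\Big(\mathbb E(u^{\mathsf T}\boldsymbol\xi_i)_+^2-(u^{\mathsf T}\boldsymbol\xi_i)_+^2\Big)\ge0 .
$$

For a unit vector $u$, symmetry gives $\sum_i\mathbb E(u^{\mathsf T}\boldsymbol\xi_i)_+^2\ge\sigma^2/2$. Lemma 1 thus implies

$$
2\delta\,\mathbf Q\ge\frac{\sigma^2}2\,1\{0<R_A(\mathbf s)\le t\}-\boldsymbol\Omega .\tag{15}
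$$

Let $\boldsymbol\varepsilon_i$ be independent random signs. The contraction principle [22, Ch. 4] states that, for an $L$-Lipschitz $\phi$ and a bounded set $T\subset\mathbb R^m$,

$$
\mathbb E\sup_{z\in T}\sum_i\boldsymbol\varepsilon_i\phi(z_i)\le L\,\mathbb E\sup_{z\in T}\sum_i\boldsymbol\varepsilon_iz_i .
$$

The map $s\mapsto s_+^2$ is $2r$-Lipschitz on $[-r,r]$. Symmetrization followed by contraction yields

$$
\mathbb E\,\boldsymbol\Omega\le2\,\mathbb E\sup_{\|u\|\le1}\sum_i\boldsymbol\varepsilon_i(u^{\mathsf T}\boldsymbol\xi_i)_+^2\le4r\,\mathbb E\Big\|\sum_i\boldsymbol\varepsilon_i\boldsymbol\xi_i\Big\|\le4r\tau .
$$

Taking expectations in (15) and using (14) bounds the shell probability by $8(\delta+r)\tau/\sigma^2$, which is (8).

## Appendix C: Proof of Lemma 2

Define

$$
f_1(z)=\inf_y\Big\{f(y)+\frac{\|y-z\|^2}{4\epsilon}\Big\},\qquad 
f^\epsilon(x)=\sup_z\Big\{f_1(z)-\frac{\|z-x\|^2}{2\epsilon}\Big\}.
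$$

Both are 1-Lipschitz. They satisfy $f-\epsilon\le f_1\le f$ and $f_1\le f^\epsilon\le f_1+\epsilon/2$. The function $f^\epsilon(x)+\|x\|^2/(2\epsilon)$ is a supremum of affine functions and hence convex. Moreover,

$$
f^\epsilon(x)-\frac{\|x\|^2}{2\epsilon}=\sup_z\Big\{\Big(f_1(z)-\frac{\|z\|^2}{4\epsilon}\Big)-\frac{\|z-2x\|^2}{4\epsilon}\Big\}
$$

is concave, because the expression in braces is jointly concave in $(x,z)$. These two properties imply that $\nabla f^\epsilon$ exists and is $1/\epsilon$-Lipschitz.

## Appendix D: Proof of Lemma 3

Write $\mathbf s=\sum_i\boldsymbol\zeta_i$, and let $\mathbf z$ be an independent standard Gaussian vector. By Kantorovich duality, it suffices to compare expectations of 1-Lipschitz functions. By Lemma 2, at a total cost of $2\epsilon$, we may take a 1-Lipschitz $f$ whose gradient is $1/\epsilon$-Lipschitz.

*Interpolation.* For $t\in[0,1]$, put

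$$
c=\sqrt{1-t},\quad\Lambda=t\Gamma+b^2I,\quad 
f_t(x)=\mathbb Ef(x+\Lambda^{1/2}\mathbf z),\quad\Phi(t)=\mathbb Ef_t(c\,\mathbf s).
$$

The values $\Phi(0)$ and $\Phi(1)$ are each within $b\sqrt d$ of the two expectations to be compared. For $0<t<1$,

$$
\Phi'(t)=\frac12\,\mathbb E\operatorname{tr}\big(\Gamma\nabla^2f_t(c\,\mathbf s)\big)-\frac1{2c}\,\mathbb E\,\mathbf s^{\mathsf T}\nabla f_t(c\,\mathbf s).
$$

Let $\mathbf v_i=\boldsymbol\zeta_i'-\boldsymbol\zeta_i$. These vectors are independent and symmetric, with $\|\mathbf v_i\|\le2b$ and $\sum_i\mathbb E\,\mathbf v_i\mathbf v_i^{\mathsf T}=2\Gamma$. Exchanging $\boldsymbol\zeta_i$ and $\boldsymbol\zeta_i'$ shows that

$$
\mathbb E\,\mathbf s^{\mathsf T}\nabla f_t(c\,\mathbf s)
=\frac12\sum_i\mathbb E\,\mathbf v_i^{\mathsf T}\big(\nabla f_t(c\,\mathbf s+c\,\mathbf v_i)-\nabla f_t(c\,\mathbf s)\big)
=\frac c2\sum_i\mathbb E\int_0^1\mathbf q_i(\theta)\,d\theta ,
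$$

where $\mathbf q_i(\theta)=\partial_{\mathbf v_i}^2f_t(c\,\mathbf s+c\theta\mathbf v_i)$.

*Quadrature.* The corrected trapezoidal rule states that

$$
\Big|\int_0^1q-\frac{q(0)+q(1)}2-\frac{\dot q(0)-\dot q(1)}{12}\Big|\le\frac{\sup|q^{(4)}|}{720}.
$$

The same exchange turns $\mathbf q_i(\theta)$ into $\mathbf q_i(1-\theta)$. Hence $\mathbb E\,\mathbf q_i(1)=\mathbb E\,\mathbf q_i(0)$ and $\mathbb E\,\dot{\mathbf q}_i(1)=-\mathbb E\,\dot{\mathbf q}_i(0)$. Up to the quadrature error, the expected integral is therefore $\mathbb E[\mathbf q_i(0)+\dot{\mathbf q}_i(0)/6]$.

Put $\mathbf y_i=\Lambda^{-1/2}\mathbf v_i$, so that $\|\mathbf y_i\|\le2$, and define

$$
\boldsymbol\eta_i=\mathbf v_i\Big[\mathbf y_i^{\mathsf T}\mathbf z+\frac c6\big((\mathbf y_i^{\mathsf T}\mathbf z)^2-\|\mathbf y_i\|^2\big)\Big].
$$

The term multiplied by $c/6$ is odd in $\mathbf v_i$, so $\sum_i\mathbb E[\boldsymbol\eta_i\mid\mathbf z]=2\Gamma\Lambda^{-1/2}\mathbf z$. Gaussian integration by parts, keeping one derivative on $f$, now gives

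$$
\Phi'(t)=-\frac14\,\mathbb E\Big[\nabla f(c\,\mathbf s+\Lambda^{1/2}\mathbf z)^{\mathsf T}\sum_i\big(\boldsymbol\eta_i-\mathbb E[\boldsymbol\eta_i\mid\mathbf z]\big)\Big]+e(t),\tag{16}
$$

where $|e(t)|\le\frac1{2880}\sum_i\mathbb E\sup_\theta|\mathbf q_i^{(4)}(\theta)|$.

*First term.* Given $\mathbf z$, the $\boldsymbol\eta_i$ are independent. Also,

$$
\sum_i\mathbb E\|\boldsymbol\eta_i\|^2\le5b^2\sum_i\mathbb E\|\mathbf y_i\|^2=10b^2\operatorname{tr}(\Gamma\Lambda^{-1})\le\frac{10b^2d}{t}.
$$

Since $\|\nabla f\|\le1$, the first term of (16) is at most $b\sqrt{d/t}$ in absolute value. Its integral over $[0,1]$ is at most $2b\sqrt d$.

*Remainder.* Of the six derivatives in $\mathbf q_i^{(4)}$, place two on $f$ and four on the Gaussian density. The fourth Hermite polynomial has Gaussian $L^2$ norm $\sqrt{24}$. The Cauchy–Schwarz inequality gives $\|\mathbf y_i\|^4\le\|\mathbf v_i\|^2\,\mathbf v_i^{\mathsf T}\Lambda^{-2}\mathbf v_i$. Thus

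$$
|\mathbf q_i^{(4)}|\le\frac{\sqrt{24}}\epsilon\,\|\mathbf v_i\|^2\|\mathbf y_i\|^4\le\frac{80b^4}{\epsilon}\,\mathbf v_i^{\mathsf T}\Lambda^{-2}\mathbf v_i ,
$$

and $|e(t)|\le b^4\operatorname{tr}(\Gamma\Lambda^{-2})/(18\epsilon)$. Each eigenvalue $\gamma$ of $\Gamma$ satisfies $\int_0^1\gamma(t\gamma+b^2)^{-2}dt\le b^{-2}$. Hence $\int_0^1|e|\le b^2d/(18\epsilon)$.

The total error is at most $2\epsilon+4b\sqrt d+b^2d/(18\epsilon)$. The choice $\epsilon=b\sqrt d$ proves (9).

## Appendix E: Proof of Lemma 4

Let $\mathbf y=\mathbf x'-\mathbf x$. For positive definite $\Sigma$, define

$$
T(\Sigma)=\mathbb E\Big[\mathbf y\mathbf y^{\mathsf T}\min\Big\{1,\frac{\kappa}{\mathbf y^{\mathsf T}\Sigma^{-1}\mathbf y}\Big\}\Big].
$$

This map is continuous, increasing in the semidefinite order, and bounded above by $\mathbb E\,\mathbf y\mathbf y^{\mathsf T}$. Fix $\eta>0$. The iterates of $\Sigma\mapsto T(\Sigma)+\eta I$ started at $\eta I$ increase and are bounded, so they converge to a fixed point $\Sigma$. With $M_\kappa=\Sigma^{-1/2}$, the fixed-point equation reads

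$$
\mathbb E\,\boldsymbol\xi\boldsymbol\xi^{\mathsf T}=I-\eta\Sigma^{-1}\preceq I .
$$

Taking traces gives $\mathbb E\min\{\|\mathbf y\|_\kappa^2,\kappa\}\le d$, which implies (11).

It remains to choose $\eta$ so that $\Sigma\succeq2\eta I$. Suppose that $\Sigma$ has a unit eigenvector $u$ with eigenvalue below $2\eta$. Then $\|\mathbf y\|_\kappa^2\ge(u^{\mathsf T}\mathbf y)^2/(2\eta)$, and (11) gives

$$
\mathbb P\big(|u^{\mathsf T}\mathbf y|\le\sqrt{2\eta\kappa}\big)\ge1-d/\kappa>0 .
$$

Since $\mathbf y$ has a density and bounded support, the left side tends to zero uniformly in $u$ as $\eta\to0$. Every sufficiently small $\eta$ therefore works.

## Appendix F: Proof of Lemma 5

Change coordinates by $M_\kappa$, and put $r=\sqrt\kappa>1$. We may assume $t=\|x-y\|>0$. For compact convex $A$ and $j\ge1$,

$$
\mathbb P(\mathbf s_j+x\in A)-\mathbb P(\mathbf s_j+y\in A)\le\mathbb P\big(0<R_{A-y}(\mathbf s_j)\le t\big).
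$$

By Lemma 4, Theorem 1 applies with $\sigma^2=j/2$ and $\tau^2=jd$. The same argument holds with $x$ and $y$ exchanged. Hence

$$
\rho(\mathbf s_j+x,\mathbf s_j+y)\le16(t+2r)\sqrt{\frac dj}\le23(t+2r)\sqrt{\frac d{j+1}} .
$$

The last bound also holds for $j=0$, where it exceeds one. Taking $j=m$ proves the claim for $\mathbf s_m$. For $\mathbf w_m(0)$, condition on $\boldsymbol\nu_m$ and use Jensen's inequality with $\mathbb E(\boldsymbol\nu_m+1)^{-1}\le1/m$.

## Appendix G: Proof of Lemma 6

Split $n=m_1+m_2$ with $m_1,m_2\ge n/3$. Both $\mathbf s_n$ and $\mathbf w_n(0)$ split into independent parts with these indices. We replace one part at a time and call the other part $\mathbf h$. Put $b_l=2\sqrt{\kappa_l}$ and $L=40\sqrt{d/n}$. In both replacements, Lemma 5 gives

$$
\rho(\mathbf h+x,\mathbf h+y)\le L\big(\|x-y\|_{\kappa_l}+b_l\big),\qquad l\le J.\tag{17}
$$

It suffices to prove that, for $m\in\{m_1,m_2\}$,

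$$
\rho\big(\mathbf s_m+\mathbf h,\mathbf w_m(0)+\mathbf h\big)\le P_{J+1}+120L\sqrt d\sum_{l\le J}b_lP_l^{3/4}.\tag{18}
$$

*Reduction to counts.* Fix a convex set $A$ and put $p_l=F(B_l)$. Layers with $p_l=0$ always have count zero and contribute nothing below. For $k=(k_1,\dots,k_{J+1})$, add to $\mathbf h$ exactly $k_l$ independent draws from $F(\cdot\mid B_l)$ for each $l$. Let $\Psi(k)$ be the probability that the result lies in $A$.

The two probabilities to be compared are $\mathbb E\Psi(\mathbf k)$ and $\mathbb E\Psi(\tilde{\mathbf k})$. Here $\mathbf k$ is multinomial with $m$ trials and cell probabilities $p_l$. The entries of $\tilde{\mathbf k}$ are independent Poisson variables with means $mp_l$.

Suppose that $k$ and $k'$ differ only in one coordinate $l\le J$. That layer is centered and bounded by $b_l$ in $\|\cdot\|_{\kappa_l}$. Couple the two sums from this layer optimally for $W_1$ in that norm, and condition on everything except $\mathbf h$. Then (10) and (17) give

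$$
|\Psi(k)-\Psi(k')|\le15Lb_l\sqrt d\,\Big(1+\big|\sqrt{k_l}-\sqrt{k_l'}\big|\Big).\tag{19}
$$

*Telescoping.* Let $k_l^\circ=\lfloor mp_l\rfloor$, and set

$$
\Psi_l(k)=\Psi(k_1^\circ,\dots,k_{l-1}^\circ,k_l,\dots,k_{J+1}),\qquad\psi_l=\Psi_l-\Psi_{l+1}.
$$

Then $\Psi=\Psi_{J+1}+\sum_{l\le J}\psi_l$. The function $\psi_l$ depends only on the counts with index at least $l$, and $|\psi_l(k)|$ is bounded by the right side of (19) with $k_l'=k_l^\circ$.

Given their total, the counts with index at least $l$ have the same multinomial law in both models. The two totals are binomial with parameters $(m,P_l)$ and Poisson with mean $mP_l$. These laws are within $P_l$ in total variation [23]. So, separately for each $l$, the counts with index at least $l$ can be coupled to agree outside an event of probability at most $P_l$. In particular, the term $\Psi_{J+1}$, which takes values in $[0,1]$, contributes at most $P_{J+1}$.

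*Moments of the counts.* Let $\mathbf j$ be binomial or Poisson with mean $\mu>0$. Its variance is at most $\mu$, and its fourth central moment is at most $\mu+3\mu^2$. Hence

$$
\mathbb E\big|\sqrt{\mathbf j}-\sqrt\mu\big|^4\le\min\Big\{\mu,\frac{\mu+3\mu^2}{\mu^2}\Big\}\le4 .
$$

It follows that $1+|\sqrt{\mathbf j}-\sqrt{\lfloor\mu\rfloor}|$ has $L^4$ norm at most $4$. Hölder's inequality on the event where the coupling fails now yields

$$
\big|\mathbb E\psi_l(\mathbf k)-\mathbb E\psi_l(\tilde{\mathbf k})\big|\le120Lb_l\sqrt d\,P_l^{3/4}.
$$

Summing over $l$ proves (18), and adding the two replacements proves (13).

## Appendix H: Proof of Lemma 7

Pass to a subsequence along which $\rho(\mathbf u_k,\mathbf v_k)$ converges to its lower limit $\ell$. Let $A$ be compact and convex, and let $A^\epsilon$ be its closed $\epsilon$-neighborhood. This set is convex and contains $A$ in its interior. By the portmanteau theorem,

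$$
\mathbb P(\mathbf u\in A)\le\liminf_k\mathbb P(\mathbf u_k\in A^\epsilon)\le\ell+\limsup_k\mathbb P(\mathbf v_k\in A^\epsilon)\le\ell+\mathbb P(\mathbf v\in A^\epsilon).
$$

Let $\epsilon\to0$, and then exchange the roles of $\mathbf u$ and $\mathbf v$.
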